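\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pd}{\partial}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bU}{\mathbf U}
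\newcommand{\kk}{\mathsf k}
\newcommand{\ff}{\mathfrak f}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\jD}{\langle D\rangle}

\title{\bfseries The Exact Stability Condition for the 2D Plasma-Vacuum Interface Problem in Ideal Incompressible MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the data near which the two-dimensional plasma-vacuum interface problem for ideal incompressible MHD, without surface tension, is locally well-posed. Liu and Luo proved well-posedness when the plasma field $h$ and the vacuum field $H$ have no common zero on the interface. We show that the problem is well-posed in $C^\infty$ near a datum if and only if
\[
|h|+|H|+|D_tH|+\max(a,0)>0
\]
on the initial interface. Here $D_t$ is the material derivative and $a$ is the Rayleigh-Taylor coefficient. Thus both fields may vanish at a point where the Rayleigh-Taylor sign is wrong, as long as the vacuum field seen by the fluid particle is changing. Under this condition we prove existence, uniqueness and continuous dependence for $H^s$ data, for all large $s$. The velocity loses one quarter of a derivative, and this loss is optimal. When the condition fails, perturbations that are small in $C^\infty$ cause norm inflation in a fixed norm.
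\end{abstract}

\tableofcontents

\section{Introduction}

Consider a planar drop of perfectly conducting, inviscid, incompressible fluid, separated from a fixed wall by vacuum. Without surface tension, its motion is governed by
\begin{equation}\label{PV}
\begin{cases}
D_tv+\nabla p=(h\cdot\nabla)h,\quad D_th=(h\cdot\nabla)v,\quad \dive v=\dive h=0&\text{in }\Omega_t,\\
\dive H=\operatorname{curl}H=0&\text{in }\cV_t,\\
p=\frac12|H|^2,\quad h\cdot n=H\cdot n=0,\quad \Gamma_t\text{ moves with }v&\text{on }\Gamma_t,\\
N\wedge H=\cJ&\text{on }\cS.
\end{cases}
\end{equation}
Here $D_t=\pd_t+v\cdot\nabla$. The container $\cU\subset\R^2$ is smooth, bounded and simply connected, with boundary $\cS$ and outer normal $N$. The plasma region $\Omega_t\Subset\cU$ is simply connected, with boundary $\Gamma_t$, outer normal $n$ and tangent $\tau=n^\perp$. The vacuum is $\cV_t=\cU\setminus\overline{\Omega_t}$. The wall current $\cJ\in C^\infty([0,1]\times\cS)$ is prescribed. A \emph{datum} is a quadruple $(\Omega_0,v_0,h_0,\cJ)$, where $v_0,h_0$ are solenoidal and $h_0$ is tangent to $\Gamma_0$.

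Write $H=\nabla^\perp\psi$ and $\mu=H\cdot\tau=\pd_n\psi$. Then
\begin{equation}\label{ell}
\begin{aligned}
&\Delta\psi=0\ \text{ in }\cV_t,\qquad \psi|_{\Gamma_t}=0,\qquad \pd_N\psi|_\cS=\cJ,\\
&-\Delta p=\tr\big(\nabla(v+h)\nabla(v-h)\big)\ \text{ in }\Omega_t,\qquad p|_{\Gamma_t}=\tfrac12\mu^2.
\end{aligned}
\end{equation}
The Rayleigh-Taylor coefficient is
\[
a=\pd_n\big(\tfrac12|H|^2-p\big)\quad\text{on }\Gamma_t.
\]
The function $\pd_t\psi$ is harmonic, equals $-\mu\,v\cdot n$ on $\Gamma_t$, and has normal derivative $\pd_t\cJ$ on $\cS$. Hence the datum determines $H$, $D_tH$ and $a$ at $t=0$.

\subsection{Backgrounds and Related Works}

Two conditions are known to stabilize the interface.
\begin{itemize}
\item \textbf{The Rayleigh-Taylor sign condition $a>0$.} For $H\equiv0$, local well-posedness was proved by \textsc{Gu and Wang} \cite{GW}. Low-regularity theories are due to \textsc{Ifrim, Pineau, Tataru and Taylor} \cite{IPTT} and, in three dimensions, to \textsc{Hao and Yang} \cite{HY}.

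\item \textbf{Non-degeneracy of the magnetic fields.} In three dimensions this means $h\times H\neq0$ on $\Gamma_t$; see \cite{MTT,SWZ,LX}. In two dimensions, \textsc{Liu and Luo} \cite[Theorem 1.1]{LL} showed that
\begin{equation}\label{ND}
|h|+|H|>0\quad\text{on }\Gamma_0
\end{equation}
suffices, whatever the sign of $a$. For $2s\in\mathbb N$ they obtained existence with $v,h\in H^s$ and $\Gamma_t\in H^{s+1/2}$ when $s\ge3$, and uniqueness and weak Lipschitz dependence when $s\ge4$. \textsc{Cai} \cite{Cai} proved global stability near a uniform field, with $H\equiv0$.
\end{itemize}

When both conditions fail at the same point, one expects ill-posedness. \textsc{Ebin}'s rotating disc \cite{Eb} is the basic example, and magnetized rotating flows are studied in \cite{HL,Hao}. For the compressible problem in three dimensions, \textsc{Trakhinin} \cite{Tr} showed that the simultaneous failure makes the frozen-coefficient problem ill-posed. We show that for \eqref{PV} frozen coefficients give the wrong criterion.

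\subsection{Two Circular Examples}\label{sec:ex}

Let $\Omega_0$ be the unit disc $B$, let $\cU=\{|x|<R\}$, and let $h_0=0$.

\emph{A rotating disc.} Take $v_0=x^\perp$ and $\cJ=\epsilon(1+R^{-2})\cos\theta$. At $t=0$,
\[
\mu=2\epsilon\cos\theta,\qquad D_t\mu=-2\epsilon\sin\theta,\qquad a=-1+O(\epsilon^2).
\]
For $\epsilon=0$ this is Ebin's example. For small $\epsilon\ne0$, the sign condition fails everywhere and \eqref{ND} fails at two points. These zeros cannot be perturbed away while the net current is zero, since $\int_{\Gamma_t}\mu=\int_\cS\cJ$. Nevertheless, Theorem \ref{thm:wp} applies for every $\epsilon\neq0$.

\emph{A current that is switched on.} Take $v_0=0$ and $\cJ=t$. The disc stays at rest, with
\begin{equation}\label{static}
\mu=Rt,\qquad a=-R^2t^2.
\end{equation}
At $t=0$ both classical conditions fail everywhere, but $D_tH\ne0$.

\subsection{Main Results}

Our stability condition, with $a_+=\max(a,0)$, is
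\begin{equation}\label{S}
|h|+|H|+|D_tH|+a_+>0\quad\text{on }\Gamma_0.
\end{equation}
Domains and fields are compared through embeddings of $\overline B$, as explained in \S\ref{sec:lag}. The current $\cJ$ always carries the $C^\infty$ topology.

\subsubsection*{Well-posedness}

\begin{theorem}\label{thm:wp}
There is an absolute constant $s_0$ with the following property. Let $s\ge s_0$ be real, and let a datum with $v_0,h_0\in H^s(\Omega_0)$ and $\Gamma_0\in H^{s+1/2}$ satisfy \eqref{S}. Then \eqref{PV} has a unique solution on some interval $[0,T]$ with
\[
v,h\in C^0_tH^{s-\frac14}(\Omega_t),\qquad \Gamma_t\in C^0_tH^s.
\]
The time $T$ is independent of $s$ and locally uniform in the datum. The solution depends continuously on the datum in these norms, and is Lipschitz with respect to weaker norms. In particular, smooth data give smooth solutions.

If \eqref{ND} holds, the same conclusions hold with $v,h\in C^0_tH^s$ and $\Gamma_t\in C_t^0H^{s+1/2}$.
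\end{theorem}

\subsubsection*{Necessity of the condition}

\begin{theorem}\label{thm:ill}
There is an absolute integer $s_1$ with the following property. Suppose that a smooth datum violates \eqref{S} at some point, and let $T,C>0$. Then every $C^\infty$-neighbourhood of this datum contains a datum for which no solution on $[0,T]$ satisfies
\[
\sup_{t\le T}\|v(t)\|_{C^{s_1}(\overline{\Omega_t})}\le C.
\]
\end{theorem}

Call \eqref{PV} \emph{well-posed near} a smooth datum if, for some $T>0$, all data in a $C^\infty$-neighbourhood have unique smooth solutions on $[0,T]$ that depend continuously on the data in $C^\infty$.

\begin{cor}
The problem \eqref{PV} is well-posed near a smooth datum if and only if \eqref{S} holds.
\end{cor}

\subsubsection*{Optimality of the loss}

\begin{theorem}\label{thm:loss}
Let $s\ge s_0$ and $s'>s-\frac14$. Consider the datum of \eqref{static}, which satisfies \eqref{S}. There are smooth initial velocities tending to $0$ in $H^s(B)$, the rest of the datum being unchanged, whose solutions satisfy $\sup_{t\le T}\|v(t)\|_{H^{s'}(\Omega_t)}\to\infty$ for every small $T>0$.
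\end{theorem}

\begin{remark}
We have not optimized $s_0$, and it is larger than $3$. So for data satisfying \eqref{ND} with $3\le s<s_0$, the theorem of \cite{LL} is not superseded. Optimality of the loss is claimed only for the velocity. In Theorem \ref{thm:ill} the current $\cJ$ is part of the datum and may be perturbed.
\end{remark}

\subsection{Crucial Strategies}

In Lagrangian coordinates, the normal displacement $w$ of the interface satisfies, to leading order,
\[
w_{tt}-(\beta^2+\nu^2)\pd_\theta^2w+A|D|w=0.
\]
The coefficients $\beta,\nu,A$ are $h\cdot\tau$, $H\cdot\tau$, $a$, up to a positive factor. This is the counterpart of the curvature equation in \cite{LL}. The coefficient $\beta$ does not depend on time, but $\nu$ does. If $A<0$, a wave of frequency $\lambda$ grows at a rate $\lambda^{1/2}$, but only while $|\beta|+|\nu|\lesssim\lambda^{-1/2}$. If $\nu_t\ne0$, this lasts for a time $O(\lambda^{-1/2})$, so the amplification is bounded uniformly in $\lambda$.

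This is effective hyperbolicity in the sense of \textsc{Ivrii and Petkov} \cite{IP}; see also \cite{Ol}. Pseudodifferential weights are a standard tool for such operators, see \textsc{Nishitani} \cite{Ni}. Here the lower order term is real, so a bounded weight and the Liouville-Green correction suffice. The remaining difficulty is that the interface is coupled at order zero to Alfv\'en waves in the interior, so the estimate must close with no loss between the two. We use different weights for the two parts, and remove $w_t$ from the interior equation by a change of unknown.

The nonlinear problem is then solved by H\"ormander's form of the Nash-Moser method \cite{H76,BH}, in a Lagrangian setting similar to \textsc{Lindblad}'s \cite{Li}. For Theorem \ref{thm:ill} we apply a convexity argument (cf.\ \cite{Lev}) to the difference of two nonlinear solutions.

The equations are linearized in \S\ref{sec:geo}, and the function spaces are set up in \S\ref{sec:tech}. The linear estimates are proved in \S\ref{sec:lin}, Theorem \ref{thm:wp} in \S\ref{sec:it}, and Theorems \ref{thm:ill} and \ref{thm:loss} in \S\ref{sec:inst}.

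\section{Geometrical Analysis}\label{sec:geo}

\subsection{The Lagrangian Formulation}\label{sec:lag}

Let $\T=\pd B$, with angle $\theta$. Choose an orientation-preserving embedding $X_0\in H^{s+1}(B)$ of $\overline B$ onto $\overline{\Omega_0}$, and put
\[
X_1=v_0\circ X_0,\qquad b=(\nabla X_0)^{-1}\,h_0\circ X_0,\qquad \pd_b=b\cdot\nabla_y .
\]
The topology on data is that of $d=(X_0,X_1,b)\in H^{s+1}\times H^s\times H^s$. The field $b$ is tangent to $\T$, so there $\pd_b=\beta(\theta)\pd_\theta$ with $|\beta|=|b|$.

Let $u=(X,b)$, where $X(t)$ is any family of embeddings and $b$ is tangent to $\T$. Define $\Omega_t=X(t,B)$, $v\circ X=X_t$ and $h\circ X=\pd_bX$, and define $\psi,p$ by \eqref{ell}. We regard all quantities as functions on $B$ or $\T$, and write $\nabla_x$, $\Delta_x$ for Eulerian derivatives. With $\Box=\pd_t^2-\pd_b^2$, problem \eqref{PV} is equivalent to
\begin{equation}\label{Lag}
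\Phi(u):=\Box X+\nabla_xp=0,\qquad (X,X_t)|_{t=0}=(X_0,X_1).
\end{equation}
Indeed, the induction equation says exactly that $h\circ X=\pd_bX$. Conversely, if $\Phi(u)=0$, then $z_\pm=v\pm h$ satisfy $(\pd_t\mp\pd_b)z_\pm=-\nabla_xp$. Taking the divergence and using \eqref{ell} gives $(\pd_t\mp\pd_b)\dive_xz_\pm=0$, so $v$ and $h$ remain solenoidal.

On $\T$ we set
\[
\ell=|\pd_\theta X|^{-1},\qquad \nu=\ell\mu,\qquad A=\ell a,\qquad q=\beta^2+\nu^2 .
\]
Where $H=0$ we have $\ell D_tH=\nu_t\tau$. So \eqref{S} says that $|\beta|+|\nu|+|\nu_t|+A_+>0$ at $t=0$.

\subsection{Linearization}

Let $\cH$ be the harmonic extension into $\Omega_t$, let $\cN=\pd_n\cH$, and let $\Delta_D^{-1}$ be the Dirichlet inverse of $\Delta_x$. Let $\widetilde\cN g$ be $-\pd_n$ of the harmonic extension of $g$ into $\cV_t$ with zero Neumann data on $\cS$.

Vary $(X,b)$ in a direction $(W,c)$, with $c$ tangent to $\T$, and put
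\[
w=W\cdot n\ \text{ on }\T,\qquad Q=\pd_bW+\pd_cX .
\]
Primes will denote Eulerian variations in this paragraph. We have $z_\pm'=W_t\pm Q-W\cdot\nabla_xz_\pm$. Since $\psi=0$ on the interface, $\psi'=-\mu w$ there, and so $\pd_n\psi'=\widetilde\cN(\mu w)$. Varying $p=\frac12|H|^2$ gives
\[
p'=\cA w:=aw+\mu\widetilde\cN(\mu w)\quad\text{on }\T .
\]
Therefore $D\Phi(u)[W,c]=F$ reads
\begin{equation}\label{lin}
W_{tt}-\pd_bQ+\nabla_x\cH\cA w=\cG,
\end{equation}
where
\begin{equation}\label{G}
\cG=F+\pd_c\pd_bX-(\nabla_x^2p)W+\nabla_x\Delta_D^{-1}\tr(\nabla_xz_+'\nabla_xz_-+\nabla_xz_+\nabla_xz_-').
\end{equation}

Let $\langle g\rangle$ be the mean of $g$ on $\T$, and let $\pd_\theta^{-1}$ be the multiplier that inverts $\pd_\theta$ and annihilates constants. Define
\[
Kg=-\nabla_x^\perp\cH\,\pd_\theta^{-1}(g/\ell).
\]
This field is divergence free and curl free, and $n\cdot Kg=g-\ell\langle g/\ell\rangle$. Since $\Omega_t$ is simply connected, it follows that
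\begin{equation}\label{K}
K\cN=\nabla_x\cH,\qquad K(n\cdot Kg)=Kg .
\end{equation}

\section{Technical Preparations}\label{sec:tech}

\subsection{Reference Flows}

For $T\le1$ and $k\ge1$ put $\|u\|_k=\|X\|_{C^2([0,T];H^k(B))}+\|b\|_{H^k(B)}$. We use two absolute integers $k_0\ll r$. The first is so large that all indices occurring in the weighted norms below are at least $2$. The second will be enlarged finitely many times.

We call $u$ a \emph{reference flow} if it is smooth in $y$, $\|u\|_r\le C_0$, and each $X(t)$ is an embedding into $\cU$ with bi-Lipschitz constant at most $C_0$ and distance at least $C_0^{-1}$ from $\cS$. It need not solve \eqref{Lag}. It is \emph{stable} if
\begin{equation}\label{stable}
|\beta|+|\nu|+|\nu_t|+A_+\ge c_0>0\quad\text{on }[0,T]\times\T .
\end{equation}
Implicit constants may depend on $C_0,c_0,\cU,\cJ$ and the Sobolev indices, but not on $T$. Put
\[
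[k]=1+\|u\|_{k+r}.
\]
Then $[0]\lesssim1$, and $[i][j]\lesssim[i+j]$ by interpolation.

Locally in $X$, the vacuum can be pulled back to a fixed annulus by an extension of $X$. The problems \eqref{ell} then become elliptic problems on fixed domains, with coefficients depending smoothly on $u$. The usual tame estimates for products, compositions and elliptic problems \cite[II.2.2, II.3.3]{Ham} give the following. The functions $n,\ell,\nu$ are $O([k])$ in $C^2_tH^k$, and $A,z_\pm,\nabla_x^2p$ are $O([k])$ in $C^1_tH^k$. Moreover,
\begin{equation}\label{D2}
\|D^2\Phi(u)[u',u'']\|_{C_tH^k}\lesssim\|u'\|_{k+r}\|u''\|_r+\|u'\|_r\|u''\|_{k+r}+[k]\|u'\|_r\|u''\|_r,
\end{equation}
and the same holds for the maps $u\mapsto\pd_bX$ and $u\mapsto n$. These bounds hold at each fixed time. Since $X_{tt}$ enters $\Phi$ linearly, it does not occur in $D^2\Phi$.

\subsection{Weighted Spaces}

The following are simple 2-microlocal spaces, cf.\ \cite{Ke}. Let $\Delta_j$, $j\ge0$, be Littlewood-Paley projections on $\R^2$ or $\T$. For $f\ge0$ on $\R^2$ with $\|f\|_{W^{1,\infty}}\lesssim1$, put $m_j=(1+2^{j/2}f)^{-1/2}$ and
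\[
\|g\|_{k,f}^2=\sum_j4^{jk}\|m_j\Delta_jg\|_{L^2}^2\ \text{ on }\R^2,\qquad
\|g\|_{k,f}^2=\sum_j4^{j(k-\frac12)}\|m_j\Delta_jg\|_{L^2}^2\ \text{ on }\T .
\]
On $B$ we use the quotient norm. These norms decrease when $f$ increases, and
\begin{equation}\label{emb}
\|g\|_{H^{k-1/4}(B)}\lesssim\|g\|_{k,f}\lesssim\|g\|_{H^k(B)},\qquad
\|g\|_{H^{k-3/4}(\T)}\lesssim\|g\|_{k,f}\lesssim\|g\|_{H^{k-1/2}(\T)} .
\end{equation}
For $f=0$ they are the norms on the right. We shall also use $f=|b|$ and $f=|b|+|\nu|$, with $b$ and $\nu$ extended to the plane.

The weights satisfy
\[
m_j(y)\lesssim m_j(y')(1+2^j|y-y'|),\qquad 2^{-(i-j)/4}m_j\le m_i\le m_j\quad(i\ge j).
\]
By the first inequality, Schur's test applies in $L^2(m_j^2)$ to kernels that decay rapidly at scale $2^{-j}$, with the same bound as in $L^2$. Hence classical Fourier multipliers have their usual mapping properties. Also, for any decomposition $g=\sum_jg_j$ on $\R^2$,
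\begin{equation}\label{syn}
\|g\|_{k,f}^2\lesssim\sum_j4^{jk}\sum_{|\alpha|\le k+1}4^{-j|\alpha|}\|m_j\pd^\alpha g_j\|_{L^2}^2,
\end{equation}
and likewise on $\T$ with $4^{j(k-1/2)}$. Indeed, $\|m_i\Delta_ig_j\|_{L^2}$ is bounded by a constant times $2^{(j-i)/4}\|m_jg_j\|_{L^2}$ if $i\le j$, and $2^{-i(k+1)}\|m_j\nabla^{k+1}g_j\|_{L^2}$ if $i>j$. Young's inequality then gives \eqref{syn}.

\subsection{Elliptic Operators}

We say that an operator $Z$ has \emph{order} $d$ if, for all $f$ as above and all integers $k\ge k_0$,
\begin{equation}\label{order}
\|Zg\|_{k,f}\lesssim\sum_{i=k_0}^k[k-i]\,\|g\|_{i+d,f}.
\end{equation}
The operators below satisfy this for every base index in a fixed range around $k_0$. Orders therefore add under composition, because $[i][j]\lesssim[i+j]$. With our indexing, the trace $\gamma$ and the harmonic extension will have order $0$.

\begin{lemma}\label{lem:ops}
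Multiplication by a function that is $O([k])$ in every $H^k$, the trace $\gamma$, and $\cH$ have order $0$. Derivatives have order $1$, the operators $\pd_\theta^{-1}$ and $\langle\cdot\rangle$ have order $-1$, and $\Delta_D^{-1}$ has order $-2$.

If $Z$ is a sum of compositions of these operators, then $[\pd_b,Z]$ is of the same form and order. So is $[\pd_t,Z]$, provided the time derivatives of the coefficients obey the same bounds.

Finally, composition with the flow of $\pm b$ for times at most $1$ satisfies \eqref{order} with $d=0$ and $f=|b|$.
\end{lemma}

\begin{proof}
Apply \eqref{syn} to $g_j=Z\Delta_jg$. At the base index, this bounds multiplication by a smooth function. It also gives $\|g\circ\kappa\|_{k_0,f\circ\kappa}\lesssim\|g\|_{k_0,f}$ for a diffeomorphism $\kappa$. The Leibniz and chain rules then give \eqref{order} for larger $k$. Along the flow of $b$, the function $|b|$ changes by at most a bounded factor, which proves the last assertion.

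The operator $\gamma\Delta_j$ has a kernel bounded by $C_L4^j(1+2^j|y-y'|)^{-L}$ for every $L$, so its weighted norm is $O(2^{j/2})$. Let $P$ be the Poisson operator of the disc. The function $P\Delta_jg$ is a harmonic polynomial; extend it to the plane by cutting it off at $|y|=1+2^{-j}$. Summation by parts bounds the resulting kernel by $C_L2^j(1+2^j|y-y'|)^{-L}$, so its weighted norm is $O(2^{-j/2})$. In both cases a derivative costs a factor $2^j$. By \eqref{syn}, $\gamma$ and $P$ have order $0$. The Green operator of the disc is $(1-P\gamma)$ applied to the convolution of a compactly supported extension of $g$ with a truncated fundamental solution. So it has order $-2$.

Now let $x_*=X(t,0)$. A conformal map of $\Omega_t$ onto $B$ is $(x-x_*)e^{\chi+i\tilde\chi}$, where $\chi$ is harmonic with boundary values $-\log|x-x_*|$ and $\tilde\chi$ is its conjugate. Its composition $\kappa$ with $X$ is a diffeomorphism of $\overline B$ with tame bounds. The Jacobian of $\kappa$ is bounded below, by Hopf's lemma and compactness. Extend $\kappa$ to a neighbourhood of $\overline B$. Up to a smooth factor, $\cH$ and $\Delta_D^{-1}$ are the conjugates by $\kappa$ of the operators of the disc. This gives their orders.

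For $Y=\pd_t$ or $Y=\pd_b$, the field $Y$ is tangent to the boundary. As in \cite{SZ}, this gives
\[
[Y,\gamma]=0,\qquad [Y,\cH]=\Delta_D^{-1}[\Delta_x,Y]\cH,\qquad [Y,\Delta_D^{-1}]=\Delta_D^{-1}[\Delta_x,Y]\Delta_D^{-1}.
\]
Also $[\pd_b,\pd_\theta^{-1}]g=\pd_\theta^{-1}(\beta_\theta g)+\langle\beta g\rangle-\beta\langle g\rangle$ and $[\pd_b,\langle\cdot\rangle]g=\langle\beta_\theta g\rangle$. The commutator assertions follow.
\end{proof}

From now on $Z(\cdots)$ denotes a linear expression in its arguments, formed with operators of order $0$. It may change from line to line. In particular $K$ has order $0$, and $\cG=Z(W_t,W,Q,c,F)$.

\subsection{Dirichlet-Neumann Operators}

\begin{lemma}\label{lem:DN}
$\cN\cA w=-\nu^2\pd_\theta^2w+A|D|w+Z(w,\nu\pd_\theta w)$.
\end{lemma}

\begin{proof}
Write $\equiv$ for equality modulo operators that map a fixed Sobolev space into every $H^k(\T)$ with norm $O([k])$. Such operators have order $0$. Let $\mathsf C$ be the Hilbert transform, so that $|D|=\pd_\theta\mathsf C$ and $\mathsf C^2\equiv-1$. The commutator of $\mathsf C$ with a smooth function has a smooth kernel with tame bounds. So does the difference between $\mathsf C$ and its conjugate by a diffeomorphism.

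The normal derivative of a harmonic function is the tangential derivative of its conjugate. Hence
\[
\cN g=\ell\pd_\theta\big[(\mathsf C(g\circ\kappa^{-1}))\circ\kappa\big],\qquad\text{so}\qquad\cN\equiv\ell\pd_\theta\mathsf C .
\]
The exterior conformal map gives the same result for the bounded harmonic extension of $g$ to $\R^2\setminus\overline{\Omega_t}$. This extension differs from the one defining $\widetilde\cN$ by a harmonic function in $\cV_t$. That function vanishes on $\Gamma_t$, and all derivatives of its Neumann data on $\cS$ are $O(\|g\|_{L^\infty})$. Thus $\widetilde\cN\equiv\ell\pd_\theta\mathsf C$ as well. It follows that
\[
\cN\cA w\equiv\ell\pd_\theta(a\mathsf Cw)-\ell\pd_\theta\big(\nu\pd_\theta(\mu w)\big).
\]
Expanding the derivatives proves the lemma.
\end{proof}

\section{Linear Propagation Estimates}\label{sec:lin}

\subsection{Separation of the Interface from the Interior}

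This subsection does not use \eqref{stable}. Treat $W$ and $w$ in \eqref{lin} for the moment as independent unknowns. Since $n\cdot\pd_cX=0$ on $\T$, the normal component of \eqref{lin} gives $\Box(W\cdot n)+\cN\cA w=g$, where
\[
g=\gamma\big[n\cdot\cG+2n_t\cdot W_t-2\pd_bn\cdot Q+\pd_bn\cdot\pd_cX+\Box n\cdot W\big].
\]
The operator $\Box$ is a product of two transport operators. So, for initial data with $(w,w_t)=(W\cdot n,\pd_t(W\cdot n))$, the constraint $w=W\cdot n$ is equivalent to
\begin{equation}\label{bdry}
\Box w+\cN\cA w=g .
\end{equation}

Put $V=W-Kw$ and $\hat Q=\pd_bV+\pd_cX$. By \eqref{K} and \eqref{bdry}, equation \eqref{lin} becomes
\[
V_{tt}-\pd_b\hat Q=\cG-Kg-[\Box,K]w=K_1w_t+Z(V_t,V,\hat Q,c,F,w,\beta\pd_\theta w).
\]
Here $K_1$ is an operator of order $0$ of the form in Lemma \ref{lem:ops}, and its coefficients are $C^1$ in time. The operator $\cA$ has cancelled. To remove $w_t$ as well, put $Y=V_t-K_1w$. Then
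\begin{gather*}
V_t=Y+K_1w,\qquad \hat Q_t-\pd_bY=\pd_b(K_1w)+\pd_cX_t,\\
Y_t-\pd_b\hat Q=Z(Y,V,\hat Q,c,F,w,\beta\pd_\theta w).
\end{gather*}
Conversely, these equations propagate the identity $\hat Q=\pd_bV+\pd_cX$.

Let $\bU=(V,Y+\hat Q,Y-\hat Q)$. By Lemmas \ref{lem:ops} and \ref{lem:DN}, the linearized problem is equivalent to
\begin{align}
\big(\pd_t-\operatorname{diag}(0,1,-1)\,\pd_b\big)\bU&=Z(\bU,c,F,w,\beta\pd_\theta w),\label{redU}\\
Lw:=w_{tt}-q\,\pd_\theta^2w+A|D|w&=Z(\bU,c,F,w,\beta\pd_\theta w,\nu\pd_\theta w,w_t).\label{redw}
\end{align}
It is essential that $w_t$ and $\nu\pd_\theta w$ do not occur in \eqref{redU}.

\subsection{Evolution of the Interface}

\begin{prop}\label{prop:scalar}
Let $u$ be a stable reference flow and $f=|b|+|\nu|$. For smooth initial data and $g\in C_tC^\infty$, the equation $Lw=g$ has a unique solution in $C_t^2C^\infty$. There are time-dependent norms $\cE_k$ of $(w,w_t)$, for integers $k\ge k_0$, such that
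\begin{gather}
\cE_k\lesssim\|w\|_{H^{k+1/4}}+\|w_t\|_{H^{k-1/2}},\label{E1}\\
\|w\|_{H^k}+\|w_t\|_{k,f}+\|\nu\pd_\theta w\|_{k,f}+\|\beta\pd_\theta w\|_{k,|b|}\lesssim\sum_{i=k_0}^k[k-i]\,\cE_i,\label{E2}\\
\cE_k(t)\lesssim\cE_k(0)+\int_0^t\Big(\|g\|_{k,f}+\sum_{i=k_0}^k[k-i]\,\cE_i\Big)dt'.\label{E3}
\end{gather}
\end{prop}

\subsubsection*{Symbolic calculus}

Let $\lambda=(1+\xi^2)^{1/2}$ and $\rho_*=(q+\lambda^{-1})^{1/2}$. Write $p\in S(M)$ if $|\pd_\theta^i\pd_\xi^jp|\lesssim M\lambda^{i/2-j}$ for all $i,j$. Our weights $M$ are comparable to products of powers of $\lambda$, $\rho_*$ and $(\beta^2+\lambda^{-1})^{1/2}$. The last two are Lipschitz in $\theta$ and at least $\lambda^{-1/2}$, so these weights are admissible for the metric $\lambda\,d\theta^2+\lambda^{-2}d\xi^2$. We use the following facts, for periodic symbols acting on periodic functions; see \cite[\S\S18.4--18.6]{H85} and \cite[Ch.~2]{Le}.
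\begin{itemize}
\item If $p_i\in S(M_i)$, then $\Op(p_1)\Op(p_2)-\Op(p_1p_2-i\pd_\xi p_1\pd_\theta p_2)\in\Op S(M_1M_2/\lambda)$. Also $\Op(p_1)^*-\Op(\bar p_1-i\pd_\theta\pd_\xi\bar p_1)\in\Op S(M_1/\lambda)$.
\item There are Sobolev spaces $H(M)$, with $H(1)=L^2$ and $H(M)'=H(1/M)$. Operators in $\Op S(M_1)$ map $H(M)$ to $H(M/M_1)$. For elliptic $p\in S(M)$ with $M\gtrsim1$, we have $\|w\|_{H(M)}\approx\|\Op(p)w\|_{L^2}+\|w\|_{L^2}$.
\item (Sharp G\aa rding inequality.) If a matrix symbol $p\in S(\lambda^{1/2})$ has Hermitian part bounded below, then so does $\Op(p)$ on $L^2$.
\end{itemize}
The constants involve only an absolute number of seminorms. We replace $|\xi|$ by a smooth function that agrees with it on $\mathbb Z$ and for $|\xi|\ge1$.

\begin{proof}[Proof of Proposition \ref{prop:scalar}]
\emph{Step 1: the modified speed.} Let $\zeta\ge0$ be a cutoff equal to $1$ on $[0,2\sup|A|+2]$. For a large constant $\Lambda$, define
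\[
\rho^2=q+\frac{A+\Lambda\nu_t^2\,\zeta(\lambda q)}{\lambda}+\frac{\Lambda}{\lambda^2},\qquad\omega=\lambda\rho .
\]
We claim that $\rho\approx\rho_*$. This is clear if $\lambda q\ge2\sup|A|+2$. Otherwise $\zeta=1$, and for large $\lambda$ we have $|\beta|+|\nu|\le c_0/2$. Then \eqref{stable} gives $A+\Lambda\nu_t^2\ge c_0/4$, if $\Lambda$ is large. Bounded $\lambda$ are covered by the last term. This is the only use of \eqref{stable}.

Since $\beta,\nu\in S(\rho_*)$, and $\lambda\rho^2\lesssim1$ on the support of $\zeta(\lambda q)$, we have
\[
\rho\in S(\rho),\qquad \pd_\theta\rho\in S(1),\qquad \rho^{-1}\in S(\omega).
\]
Put
\[
e=\frac{\nu_t^2}{\lambda\rho^3}\in S(\lambda^{1/2}),\qquad\sigma=\frac{\nu\nu_t}{2\rho^2}\in S(\rho^{-1}),\qquad\phi=\frac{\nu\nu_t}{\rho_*}\in S(1).
\]
Let $\kk$ denote any symbol of the form $ep_1+p_0$ with $p_0,p_1\in S(1)$. Then
\begin{equation}\label{ids}
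q\xi^2+A|\xi|=\omega^2+\omega\kk,\qquad \rho_t/\rho=2\sigma+\kk,\qquad \sigma^2=\omega\kk,\qquad\sigma_t=\omega\kk .
\end{equation}
Indeed, these follow from $\omega^2-q\xi^2-A|\xi|\in\Lambda\lambda\nu_t^2\zeta+S(1)$ and from the identities
\begin{gather*}
\frac{\rho_t}\rho=2\sigma+\frac{\Lambda\nu\nu_t^3\zeta'}{\rho^2}+\frac{A_t+2\Lambda\nu_t\nu_{tt}\zeta}{2\lambda\rho^2},\\
\sigma^2=\omega e\,\frac{\nu^2}{4\rho^2},\qquad
\sigma_t=\frac{\omega e}2+\frac{\nu\nu_{tt}}{2\rho^2}-2\sigma\frac{\rho_t}{\rho}.
\end{gather*}
Since $\beta$ does not depend on time,
\begin{equation}\label{phit}
\phi_t=\frac{\nu_t^2(\beta^2+\lambda^{-1})}{\rho_*^3}+\frac{\nu\nu_{tt}}{\rho_*}\ge C^{-1}e-C,\qquad \phi_t\in S(\lambda^{1/2}).
\end{equation}

\emph{Step 2: the norms.} For a large constant $N_0$, put $M=\lambda^{k_0-3/4}\rho^{-1/2}\exp(-N_0\phi)$. Then $M\in S(M)$ and $\pd_\theta M\in S(M/\rho)$. Define
\[
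\cE_k=\sum_{i\le k-k_0}\big(\|\pd_\theta^iw\|_{H(M\omega)}+\|\pd_\theta^iw_t\|_{H(M)}\big).
\]

The norm of $H(M)$ is equivalent to $\|\cdot\|_{k_0,f}$. To see this, note that the symbols
\[
\sum_j\pm2^{j(k_0-1/2)}(1+2^jq)^{-1/4}\Delta_j(\xi)
\]
are bounded in $S(M)$, uniformly in the signs. Averaging over the signs gives $\|\cdot\|_{k_0,f}\lesssim\|\cdot\|_{H(M)}$. The same argument for $1/M$, together with duality, gives the converse. Likewise, $\|\cdot\|_{k_0,|b|}$ is the norm of $H(\lambda^{k_0-3/4}\rho_0^{-1/2})$, where $\rho_0=(\beta^2+\lambda^{-1})^{1/2}\lesssim\rho$.

Now $\lambda^{k_0}\lesssim M\omega\lesssim\lambda^{k_0+1/4}$ and $M\lesssim\lambda^{k_0-1/2}$. Also $\nu\xi\in S(\omega)$ and $\beta\xi\in S(\lambda\rho_0)$, while
\[
\frac{M\omega}{\lambda\rho_0}\approx\lambda^{k_0-3/4}\frac{\rho^{1/2}}{\rho_0}\gtrsim\lambda^{k_0-3/4}\rho_0^{-1/2}.
\]
With the Leibniz rule, this proves \eqref{E1} and \eqref{E2}.

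\emph{Step 3: the basic estimate.} Put
\[
u_1=\Op(M\omega)w,\qquad u_2=\Op(M)w_t+\Op(M\sigma)w .
\]
By ellipticity, $\cE_{k_0}^2\approx\|u_1\|^2+\|u_2\|^2+\|w\|^2+\|w_t\|^2$, with $L^2$ norms on the right. By \eqref{ids},
\[
M_t=M(-\sigma+\kk-N_0\phi_t),\qquad(M\omega)_t=M\omega(\sigma+\kk-N_0\phi_t).
\]
The two terms $\pm\Op(M\sigma)w_t$ in $\pd_tu_2$ cancel, and we get
\begin{align*}
\pd_tu_1&=\Op(M\omega)w_t+\Op(M\omega\sigma)w+\Op\big(M\omega(\kk-N_0\phi_t)\big)w,\\
\pd_tu_2&=\Op(M)w_{tt}+\Op\big(M(\kk-N_0\phi_t)\big)w_t+\Op\big(M(\omega\kk-N_0\phi_t\sigma)\big)w .
\end{align*}

We now factor these operators. In $\Op(\omega)\Op(M)$, $\Op(\omega)\Op(M\omega)$ and $\Op(M)\Op(\omega^2)$, a $\theta$-derivative of the right factor costs only $\rho^{-1}$. So the composition errors gain a factor $(\lambda\rho)^{-1}=\omega^{-1}$. In all other compositions the general gain $\lambda^{-1/2}$ suffices, because $\kk,\phi_t,\sigma\in S(\lambda^{1/2})$. Using $Lw=g$ and \eqref{ids}, we obtain for $\mathbf u=(u_1,u_2)$
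\[
\pd_t\mathbf u=\begin{pmatrix}0&1\\-1&0\end{pmatrix}\Op(\omega)\mathbf u-\Op(N_0\phi_t-\mathbf k)\mathbf u+\binom{0}{\Op(M)g}+O_{L^2}(\cE_{k_0}).
\]
Here $\mathbf k$ is a matrix of symbols of type $\kk$, and it does not depend on $N_0$.

The first operator is skew-adjoint up to a bounded one, because $\pd_\theta\pd_\xi\omega\in S(1)$. By \eqref{phit} we can fix $N_0$ so that the Hermitian part of $N_0\phi_t-\mathbf k$ is bounded below. The sharp G\aa rding inequality now gives
\[
\frac d{dt}\big(\|\mathbf u\|^2+\|w\|^2+\|w_t\|^2\big)\lesssim\cE_{k_0}\big(\cE_{k_0}+\|g\|_{k_0,f}\big).
\]
This proves \eqref{E3} for $k=k_0$.

\emph{Step 4: higher derivatives and existence.} Apply Step 3 to $\pd_\theta^iw$. The commutator of $\pd_\theta^i$ with $L$ contains the term $iq_\theta\pd_\theta^{i+1}w$. Since $q_\theta\xi\in S(\omega)$, its $H(M)$ norm is bounded by $\cE_{k_0+i}$. The other terms are multiples of $\pd_\theta^jq\,\pd_\theta^{i+2-j}w$ with $j\ge2$, and of $\pd_\theta^jA\,|D|\pd_\theta^{i-j}w$ with $j\ge1$. They contain at most $i$ derivatives of $w$, and are bounded by the sum in \eqref{E3}.

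For existence, replace $\beta^2$ by $\beta^2+\epsilon^2$. The equation becomes strictly hyperbolic and has a smooth solution. The estimates above are uniform in $\epsilon$, so we may let $\epsilon\to0$. Uniqueness follows from \eqref{E3}.
\end{proof}

\subsection{The Full Linearized Problem}

Define
\[
\cF(u)=\big(\Phi(u),X(0),X_t(0),b\big),\qquad\cO(u)=(X,X_t,\pd_bX,n).
\]
We measure the values of $\cF$ in the norm $\|\cdot\|_k$ of $C_tH^k\times H^{k+1}\times H^k\times H^k$. We measure those of $\cO$ in the norm $\tn{\cdot}_k$ of $(C_tH^{k-1/4}(B))^3\times C_tH^{k-1}(\T)$.

\begin{prop}\label{prop:lin}
At a stable reference flow, $D\cF(u)$ has an inverse $\Psi(u)$ on spatially smooth functions. For integers $k$, it satisfies
\begin{align}
\|\Psi(u)\mathbf g\|_k&\lesssim\|\mathbf g\|_{k+r}+[k]\|\mathbf g\|_r&&(k\ge1),\label{tame}\\
\tn{D\cO(u)\Psi(u)\mathbf g}_k&\lesssim\|\mathbf g\|_k+[k]\|\mathbf g\|_{k_0}&&(k\ge k_0).\label{sharp}
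\end{align}
If $q$ is bounded below, \eqref{sharp} holds with the norm of $(C_tH^k)^3\times C_tH^{k-1/2}$ on the left.
\end{prop}

\begin{proof}
Let $\mathbf g=(F,W(0),W_t(0),c)$ and $I_k=\cE_k+\|\bU\|_{k,|b|}$. By \eqref{emb} and \eqref{E1}, we have $I_k(0)\lesssim\sum_i[k-i]\|\mathbf g\|_i$.

Estimate \eqref{redU} by Duhamel's formula and Lemma \ref{lem:ops}, with the weight function $|b|$. Estimate \eqref{redw} by \eqref{E3} and Lemma \ref{lem:ops}, with the weight function $f=|b|+|\nu|\ge|b|$. By \eqref{E2}, every argument on the right of each equation is controlled in the norm used for that equation. Therefore
\[
I_k(t)\lesssim\sum_{i=k_0}^k[k-i]\Big(\|\mathbf g\|_i+\int_0^tI_i\,dt'\Big).
\]
The same Volterra inequality shows that Picard iteration for \eqref{redU}--\eqref{redw} converges for every $k$. This gives existence and uniqueness. Since $[0]\lesssim1$, Gronwall's lemma, induction on $k$ and interpolation give
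\[
\sup_tI_k\lesssim\sum_{i=k_0}^k[k-i]\|\mathbf g\|_i\lesssim\|\mathbf g\|_k+[k]\|\mathbf g\|_{k_0}.
\]

The fields $W,W_t,Q$ are of the form $Z(\bU,w,w_t,\beta\pd_\theta w)$, so \eqref{emb} bounds them in $H^{k-1/4}$. The variation of $n$ is $-\ell(\pd_\theta w-W\cdot\pd_\theta n)\tau$, which is bounded in $H^{k-1}(\T)$. This proves \eqref{sharp}. Reading $W_{tt}$ from \eqref{lin} gives \eqref{tame}.

If $q$ is bounded below, then $\rho\approx1$. Use the weight function $0$ throughout, and replace $k_0-\frac34$ by $k_0-\frac12$ in the definition of $M$. Then $\cE_k\approx\|w\|_{H^{k+1/2}}+\|w_t\|_{H^{k-1/2}}$, and the same proof gives the last assertion.
\end{proof}

\section{Construction of Iterates}\label{sec:it}

We now prove Theorem \ref{thm:wp}. The constant $s_0$ is a sufficiently large multiple of $r$.

\subsection{Initial Settings}

Let $d$ be the datum, and let $d^0$ be a smooth approximation of it with tangent $b$-component. Let $u^0$ have the data $d^0$ and be quadratic in $t$, with $X_{tt}$ chosen so that $\Phi(u^0)|_{t=0}=0$. The norm $\|u^0\|_{s_0-r}$ stays bounded as $d^0\to d$. Recall that $\nu_t$ and $A$ are $C^1$ in time. By \eqref{S}, there is therefore a time $T_1>0$ such that all spatially smooth $u$ in a fixed $\|\cdot\|_r$-ball about $u^0$ are stable reference flows on $[0,T_1]$. This holds uniformly for $d^0$ near $d$.

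Let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and supported in $[-2,2]$. For $2T\le T_1$ put
\[
\ff=\big(-\chi(t/T)\Phi(u^0),\,d-d^0\big).
\]
A solution of $\cF(u)=\cF(u^0)+\ff$ on $[0,T_1]$ solves \eqref{Lag} on $[0,T]$. With $m_0=4r+2$, we have $\|\ff\|_{m_0}\lesssim T+\|d-d^0\|_{m_0}$, which we can make as small as we wish.

Define spatial smoothing operators $S_j$ by extension to $\R^2$, Fourier cutoff at frequency $2^j$, and restriction. For the $b$-component, follow this by the projection $b\mapsto b-yP(y\cdot b|_\T)$ onto tangent fields. Put $R_0=S_0$ and $R_j=S_j-S_{j-1}$. For $k,m\ge1$,
\[
\|S_j\cdot\|_k\lesssim2^{j(k-m)_+}\|\cdot\|_m,\qquad\|R_j\cdot\|_k\lesssim2^{j(k-m)}\|\cdot\|_m .
\]
The second bound also holds for $1-S_j$ when $k\le m$.

\subsection{The Iterative Process}

Set $u_0=0$ and $u_{j+1}=u_j+\eta_j$, where
\begin{gather*}
\eta_j=\Psi(u^0+S_ju_j)g_j,\qquad g_j=R_j\ff-R_j\sum_{i\le j-2}e_i-S_je_{j-1},\\
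e_j=\cF(u^0+u_{j+1})-\cF(u^0+u_j)-g_j,\qquad e_{-1}=0 .
\end{gather*}
Summing in $j$ gives
\begin{equation}\label{tele}
\cF(u^0+u_{j+1})-\cF(u^0)=S_j\ff+(1-S_j)\sum_{i<j}e_i+e_j .
\end{equation}
For $m\in\{m_0,s\}$ put
\[
\alpha_j(m)=\|\ff\|_m+\sum_{i<j}\big(\|e_i\|_m+2^{i(m-1)}\|e_i\|_1\big).
\]
Then $\|g_j\|_k\lesssim2^{j(k-m)}\alpha_j(m)$ for all $k\ge1$.

Assume inductively that $\alpha_j(m_0)\le2\|\ff\|_{m_0}$. As long as $\|u_i\|_r$ is small, we have $[k]\lesssim2^{ik}$ at $u^0+S_iu_i$. So \eqref{tame} gives
\[
\|\eta_i\|_k\lesssim2^{i(k+r-m)}\alpha_i(m)\qquad(i\le j).
\]
Taking $k=r$ and $m=m_0$ shows that $\|u_{i+1}\|_r\lesssim\|\ff\|_{m_0}$ does stay small. Summing at the index $\max(k,m)$ gives
\[
\|(1-S_j)u_j\|_k\lesssim2^{j(k+r-m)}\alpha_j(m)\qquad(k\ge1).
\]
By Taylor's formula, $e_j$ is an average of terms $D^2\cF[(1-S_j)u_j+\vartheta\eta_j,\eta_j]$ with $0\le\vartheta\le1$. They are evaluated at points where $[k]\lesssim2^{jk}$. By \eqref{D2},
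\begin{equation}\label{ej}
\|e_j\|_k\lesssim2^{j(k+4r-m-m_0)}\alpha_j(m)\alpha_j(m_0)=2^{j(k-m-2)}\alpha_j(m)\alpha_j(m_0).
\end{equation}
These bounds extend to real $k$ by interpolation. Hence
\[
\alpha_{j+1}(m)\le\big(1+C_m4^{-j}\alpha_j(m_0)\big)\alpha_j(m).
\]

The constant $C_{m_0}$ involves only an absolute number of derivatives of $u^0$, so it is bounded as $d^0\to d$. We fix $d^0$ and $T$ so that $\|\ff\|_{m_0}$ is small enough to close the induction. This choice is independent of $s$, and it works for all nearby data. The inequality for $m=s$ then gives $\alpha_j(s)\lesssim\|\ff\|_s$. Thus $u^0+u_j$ converges in $\|\cdot\|_{s-r-1}$, and by \eqref{tele} the limit $u$ solves \eqref{Lag} on $[0,T]$.

\subsection{Sharp Regularity}

The first component of $\ff$ is smooth. So $\|R_j\ff\|_k\lesssim2^{j(k-s)}\epsilon_j$, where $(\epsilon_j)\in\ell^2$ is formed from the dyadic norms of the extension of $\ff$. By \eqref{ej}, $\|g_j-R_j\ff\|_k\lesssim2^{j(k-s-1)}$.

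The increment $o_j=\cO(u^0+u_{j+1})-\cO(u^0+u_j)$ equals $D\cO(u^0+S_ju_j)\eta_j$, up to an error that obeys \eqref{ej}. At $u^0+S_ju_j$ we have $[k]\lesssim1+2^{j(k+2r+1-s)}$. Hence \eqref{sharp} gives, for all integers $k>k_0$,
\begin{equation}\label{oj}
\tn{o_j}_k\lesssim2^{j(k-s)}(\epsilon_j+2^{-j}).
\end{equation}
Use this for one $k<s$ and one $k>s$. It follows that $\sum o_j$ converges in $\tn{\cdot}_s$, with tails bounded by those of $(\epsilon_j+2^{-j})$ in $\ell^2$.

Therefore $X,X_t,\pd_bX\in C_tH^{s-1/4}$, which is the asserted regularity of $v$ and $h$. Also $n\in C_tH^{s-1}(\T)$, and the arclength function lies in $C_tH^{s-3/4}(\T)$. So $\Gamma_t\in C_tH^s$. Under \eqref{ND}, use instead the last assertion of Proposition \ref{prop:lin}.

\subsection{Uniqueness and Continuous Dependence}

Let $u$ be the solution just constructed. Let $\tilde u$ be any solution in the class of the theorem, with datum $(\tilde d,\tilde\cJ)$. Both are bounded in $\|\cdot\|_{8r+1}$. Put $\delta=\|\tilde d-d\|_{r+1}+\|\tilde\cJ-\cJ\|_{C^r}$.

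By density, the bound $\|u'\|_1\lesssim\|D\cF(u)u'\|_{r+1}$ holds at this regularity, on every interval $[0,t]$ with $t\le T$. As long as $\|\tilde u-u\|_1$ is small, Taylor's formula, \eqref{D2} and interpolation give
\begin{equation}\label{lip}
\|\tilde u-u\|_1\lesssim\delta+\|\tilde u-u\|_{2r+1}^2\lesssim\delta+\|\tilde u-u\|_1^{3/2}.
\end{equation}
At $t=0$ the left side is $O(\delta)$, by the equation. For small $\delta$, continuity in $t$ now gives $\|\tilde u-u\|_1\lesssim\delta$ on $[0,T]$. This proves uniqueness and the weak Lipschitz bound.

Finally, take a convergent sequence of data and use the same $d^0$ for all of them. The sequences $(\epsilon_j)$ form a precompact set in $\ell^2$. By \eqref{oj}, the tails of $\sum o_j$ are uniformly small in $\tn{\cdot}_s$, and each partial sum is uniformly bounded in $\tn{\cdot}_{s+1}$. Together with convergence in a low norm, this gives convergence in $\tn{\cdot}_s$. Theorem \ref{thm:wp} is proved. \qed

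\section{Instability}\label{sec:inst}

\subsection{Proof of Theorem \ref{thm:ill}}

Suppose that $h=H=D_tH=0$ and $a\le0$ at a point $x_0\in\Gamma_0$. Suppose, for contradiction, that all data in an open $C^\infty$-neighbourhood have solutions on $[0,T]$ with $\|v\|_{C^{s_1}}\le C$.

Then their flow maps are uniformly bounded in $C^{s_1}$ and, for a short time, uniformly embedded. By \eqref{Lag}, they are uniformly bounded in $\|\cdot\|_{s_1-4}$. Fix $k=k_0$. For $s_1$ large, the reduction \eqref{redU}--\eqref{redw} is valid at these solutions. Its operators $Z$ are uniformly bounded on $H^k(B)$ and $H^{k-1/2}(\T)$, by Lemma \ref{lem:ops} with $f=0$.

\subsubsection*{Step 1: choice of a datum}

We make four small perturbations within the neighbourhood.

(a) Replace $v_0$ by $v_0\pm\epsilon x^\perp$. The average of the two new pressures exceeds the old one by $2\epsilon^2\Delta_D^{-1}1$, whose outer normal derivative is positive. So one of the two signs gives $a(x_0)<0$. The initial fields $h,H$ do not change, and $\nu_t$ changes by $O(\epsilon)$. We take (b) and (c) so small that $a$ stays negative near $x_0$.

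(b) If $\cJ(0)\equiv0$, add to $\cJ$ a small nonzero function on $\cS$ whose field vanishes at $x_0$. This imposes only one linear condition. Now $\mu(x_0)=0$, and by uniqueness for the Cauchy problem for $\psi$, the function $\mu$ vanishes identically on no arc. Let $\mu_1$ be the field on $\Gamma_0$ generated by the current $1$. It is positive, by Hopf's lemma. By Sard's theorem, there is a point $x_*=X_0(\theta_*)$ arbitrarily near $x_0$ at which $\mu/\mu_1$ takes a regular value. Subtract this small value from $\cJ$. Then all zeros of $\nu(0,\cdot)$ are simple, and $\theta_*$ is one of them.

(c) Add to $h_0$ a small field $\nabla^\perp\chi$ with $\chi|_{\Gamma_0}=0$. This changes $\beta$ by an arbitrary small function. So we can arrange that $\beta(\theta_*)=0$, and that $\beta\ne0$ at the other zeros of $\nu(0,\cdot)$.

(d) Add a small multiple of $t$ to $\cJ$, so that $\nu_t(0,\theta_*)=0$. This changes nothing else at $t=0$ among $\beta,\nu,A$.

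Now let $\delta\to0$, and add to $h_0$ the field $\delta\nabla^\perp\chi_1$, where $\chi_1=0$ and $\pd_n\chi_1=1$ on $\Gamma_0$. This does not affect $\nu$ or $\nu_t$ at $t=0$. Let $u=(X,b)$ be the corresponding solution. Then
\[
\beta(\theta_*)\approx\delta,\qquad\nu(t,\theta)=\nu(0,\theta)+O(t|\theta-\theta_*|+t^2),\qquad|\nu_t|\lesssim|\theta-\theta_*|+t .
\]
Hence, for $0\le t\le t_\delta:=\delta^{7/8}$,
\begin{equation}\label{qd}
\sqrt q\approx|\theta-\theta_*|+\delta,\qquad|q_t|\lesssim\delta^{-1/8}q .
\end{equation}
Also $A(0,\cdot)$ has a negative upper bound near $\theta_*$, uniformly in $\delta$.

\subsubsection*{Step 2: the difference of two solutions}

Let $(\tilde X,b)$ be the solution for a second datum in the neighbourhood, with the same $b$ and $\cJ$, and with $\tilde X(0)$ close to $X_0$. Put $W=\tilde X-X$. Then $D\Phi(u)[W,0]=F$, and at each time
\[
\|F\|_{H^k}\lesssim\|(W,W_t)\|_{H^{k+r}}^2\lesssim\|(W,W_t)\|_{H^k}.
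\]
The second inequality follows by interpolation with the assumed bound in $H^{k+2r}$.

Define $w$ and $\bU$ from $W$, and put $y=\jD^{k-1/2}w$. Below, $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\T)$. Set
\begin{gather*}
\cL=-\pd_\theta q\pd_\theta+\jD^{1/2}A\jD^{1/2},\qquad G=\|y\|^2,\qquad E=\|y_t\|^2+(\cL y,y)+\|\bU\|_{H^k}^2,\\
I^2=\|y_t\|^2+\|\sqrt q\,\pd_\theta y\|^2+\delta^{-2}G+\|\bU\|_{H^k}^2 .
\end{gather*}
Commute $\jD^{k-1/2}$ through \eqref{redw}. Since $|q_\theta|\lesssim\sqrt q$, the commutators are $O(I)$ in $L^2$. Together with the transport estimate for \eqref{redU}, this gives
\[
\|y_{tt}+\cL y\|\lesssim I,\qquad\frac d{dt}\|\bU\|_{H^k}^2\lesssim I^2 .
\]
By \eqref{qd},
\[
\|y\|_{H^{1/2}}^2\lesssim\delta^{-1}\|y\|\,\|\sqrt q\,\pd_\theta y\|+G .
\]
It follows that $I^2\lesssim E+C\delta^{-2}G$. Using the bound on $q_t$ in \eqref{qd}, we obtain
\begin{equation}\label{Ep}
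E'\lesssim\delta^{-1/8}(E+C\delta^{-2}G).
\end{equation}
By the Cauchy-Schwarz inequality,
\begin{equation}\label{Gpp}
G''\ge4\|y_t\|^2-2E-CIG^{1/2}\ge\frac{(G')^2}{G}-2E-CIG^{1/2}.
\end{equation}

\subsubsection*{Step 3: choice of the second datum}

Let $\chi$ be a bump function, and put
\[
y_0=\chi\Big(\frac{\theta-\theta_*}\delta\Big)\cos\big(\eta\delta^{-2}(\theta-\theta_*)\big).
\]
On its support, $q\lesssim\delta^2$ and $A$ is uniformly negative at $t=0$. Also $\jD^{1/2}y_0=\eta^{1/2}\delta^{-1}(y_0+o(\|y_0\|))$ in $L^2$. So for a fixed small $\eta>0$ there is $c_1>0$ such that, at $t=0$,
\[
(\cL y_0,y_0)\le\big(C\eta^2-C^{-1}\eta+o(1)\big)\delta^{-2}\|y_0\|^2\le-4c_1^2\delta^{-2}\|y_0\|^2 .
\]

Let $g_0=\jD^{1/2-k}y_0$. Using stream functions, extend $v_0$ and the Eulerian field $Kg_0$ to solenoidal fields on the plane. Call the second extension $\Xi$. Each $C^j$ norm of $\Xi$ is bounded by a power of $1/\delta$. Put $\epsilon=\exp(-\delta^{-1/10})$.

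Let $\tilde X(0)$ be $X_0$ followed by the time-$\epsilon$ flow of $\Xi$. Take the initial velocity $v_0+c_1\delta^{-1}\epsilon\,\Xi$, and keep $b$ and $\cJ$. The flow of $\Xi$ preserves area, so the new magnetic field is solenoidal and tangent. This datum lies in the neighbourhood when $\delta$ is small.

Up to errors $O(\epsilon^2\delta^{-C})$ in any fixed norm, we have at $t=0$
\[
W=\epsilon Kg_0,\qquad W_t=c_1\delta^{-1}W+(W\cdot\nabla)v_0,\qquad V=0 .
\]
The last identity follows from \eqref{K}. The mean $\langle g_0/\ell\rangle$ is smaller than any power of $\delta$, so $y(0)=\epsilon y_0+O(\epsilon\delta^{10})$ in $H^1$. It follows that, at $t=0$,
\[
\|y_t-c_1\delta^{-1}y\|+\|\bU\|_{H^k}\lesssim\|y\| .
\]
Consequently
\[
E(0)<0,\qquad G(0)\approx\epsilon^2\delta,\qquad G'(0)/G(0)=2c_1\delta^{-1}+O(1).
\]

\subsubsection*{Step 4: growth}

Consider the largest interval $[0,t]\subset[0,t_\delta]$ on which $G'\ge c_1\delta^{-1}G$. On it, $\int_0^{t'}G\lesssim\delta G(t')$. Since $E(0)<0$, \eqref{Ep} and Gronwall's lemma give $E\le C\delta^{-9/8}G$. Hence $I^2\lesssim\delta^{-2}G$, and \eqref{Gpp} yields
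\[
(G'/G)'\ge-C\delta^{-9/8}.
\]
Thus $G'/G\ge2c_1\delta^{-1}-C\delta^{-1/4}$ on this interval, which must therefore be all of $[0,t_\delta]$. We conclude that
\[
G(t_\delta)\gtrsim\delta\exp\big(c_1\delta^{-1/8}-2\delta^{-1/10}\big)\to\infty .
\]
This contradicts the uniform bounds on $X$ and $\tilde X$. \qed

\subsection{Proof of Theorem \ref{thm:loss}}

At the solution \eqref{static}, $X$ is the identity, $b=0$, and $p$ is constant in space. So $\cG=F$ in \eqref{G} when $c=0$. Let $z=x_1+ix_2$, and let $j$ be a large integer. We have $\widetilde\cN\cos j\theta=j\tanh(j\log R)\cos j\theta$. Hence $W=\alpha(t)j^{-1}\nabla\operatorname{Re}z^j$ solves the homogeneous linearized equation if
\[
\alpha''+\omega_j^2t^2\alpha=0,\qquad\omega_j^2=R^2j\big(j\tanh(j\log R)-1\big)\approx j^2 .
\]
Take $\alpha(0)=0$ and $\alpha'(0)=1$. Then $\alpha'(t)=\varphi'(\omega_j^{1/2}t)$, where $\varphi$ is a fixed nonzero solution of $\varphi''+t^2\varphi=0$. The Liouville-Green approximation gives
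\[
\varphi'(t)=Ct^{1/2}\big(\cos(t^2/2+C')+o(1)\big)\quad\text{as }t\to\infty,\qquad C\ne0 .
\]
So $\max_{[0,T]}|\alpha'|\approx j^{1/4}$ for each fixed $T>0$.

Let $\epsilon_j=j^{1/2-s}/\log j$, and take $v_0=\epsilon_jj^{-1}\nabla\operatorname{Re}z^j$. Then $\|v_0\|_{H^s}\lesssim1/\log j$ and $\|v_0\|_{H^{r+1}}\lesssim j^{r+1-s}$. By Theorem \ref{thm:wp}, the solutions $X$ exist on a common interval. The argument for \eqref{lip} gives
\[
\|X-\mathrm{id}-\epsilon_jW\|_{C^2_tH^1}\lesssim j^{3(r+1-s)/2}=o(\epsilon_j),
\]
since $s_0>3r+3$. So at some time in $[0,T]$, the $j$-th Fourier coefficient of the radial component of $X_t|_\T$ has size $\epsilon_jj^{1/4}$. By the trace theorem,
\[
\sup_{t\le T}\|X_t\|_{H^{s'}(B)}\gtrsim j^{s'-s+1/4}/\log j\to\infty .
\]
If $v$ were bounded in $L^\infty_tH^{s'}$ along a subsequence, then so would be its flow $X$ and the composition $X_t=v\circ X$. This proves the theorem. \qed

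\end{document}
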